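\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\bad}{\operatorname{bad}}

\title[Joining measures on regular covers]{Joining measures for horocycle flows on regular covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pan extended Ratner's classification of joinings of horocycle flows to $\Z$- and $\Z^2$-covers of compact hyperbolic surfaces. We prove that every ergodic joining between two infinite regular covers of finite area surfaces is algebraic, whatever the deck groups are. This includes $\Z^d$-covers for all $d$. We also show that the ergodic joinings of such a cover with \emph{arbitrary} surfaces are all algebraic exactly when its geodesic flow is ergodic, provided its horocycle flow is ergodic. The same criterion holds for surfaces of subexponential growth and for surfaces of bounded geometry. In particular, for $d\ge3$ the horocycle flow of a $\Z^d$-cover is isomorphic to those of uncountably many pairwise incommensurable surfaces.
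\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Ratner \cite{R2}, an ergodic joining of two horocycle flows of finite volume is either the product measure or comes from a common finite cover. For geometrically finite groups, Flaminio and Spatzier \cite{FS} proved isomorphism rigidity and Mohammadi and Oh \cite{MO} classified joinings; Warren \cite{Wa} treated higher dimensions. In infinite genus, the only classification we know of is that of Pan \cite{Pa}, for $\Z$- and $\Z^2$-covers of compact surfaces. Her proof needs the geodesic flow to be ergodic, which fails for $\Z^d$-covers with $d\geq3$ \cite{Re}. Here we treat all regular covers of finite area surfaces, and we determine when ergodicity of the geodesic flow is really needed.

Let $G=\operatorname{PSL}_2(\R)$, and let $U,A,U^+$ be the groups formed by the elements
\[
u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
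a_s=\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},\qquad
v_c=\begin{pmatrix}1&0\\c&1\end{pmatrix}.
\]
Throughout, $\Gamma_1,\Gamma_2<G$ are discrete, torsion-free and non-elementary, and $S_1=\Gamma_1\backslash\HH$ has \emph{infinite area}. Put
\[
X=\Gamma_1\backslash G,\qquad Y=\Gamma_2\backslash G,\qquad Z=X\times Y .
\]
The right actions of $U$ and $A$ are the horocycle and geodesic flows, always taken with Haar measure. We write $\Delta$ for the diagonal embedding of $G$ in $G\times G$. We call $\Gamma_i$ a \emph{regular cover} if it is a normal subgroup of infinite index in a torsion-free lattice $\Lambda_i$. It is a \emph{$\Z^d$-cover} if moreover $\Lambda_i$ is cocompact and $\Lambda_i/\Gamma_i\cong\Z^d$.

\begin{defn}
A \emph{$U$-joining} is a $\Delta(U)$-invariant Borel measure on $Z$ whose two marginals are finite positive multiples of the Haar measures. It is a \emph{finite cover self-joining} if there are $q\in G$ and $r\in\R$ such that $\Gamma_0=\Gamma_1\cap q^{-1}\Gamma_2q$ has finite index in both $\Gamma_1$ and $q^{-1}\Gamma_2q$, and the joining is the image of a Haar measure on $\Gamma_0\backslash G$ under $\Gamma_0g\mapsto(\Gamma_1g,\Gamma_2qgu_r)$.
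\end{defn}

Our first main result has no assumption on the deck groups or on the geodesic flow.

\begin{thm}\label{covers}
If $\Gamma_1$ and $\Gamma_2$ are regular covers, then every ergodic $U$-joining on $Z$ is a finite cover self-joining.
\end{thm}

Ergodic joinings can exist only if the horocycle flows are ergodic. For a regular cover this happens exactly when the surface has no non-constant bounded harmonic function \cite{Ka}.

In Pan's theorem the group $\Gamma_2$ is arbitrary. Our second main result says how far that form of the statement extends.

\begin{thm}\label{dichotomy}
Suppose that the horocycle flow on $X$ is ergodic and that one of the following holds:
\begin{enumerate}[\rm(a)]
\item $\Gamma_1$ is a regular cover;
\item the area of a ball of radius $R$ about a fixed point of $S_1$ is $e^{o(R)}$;
\item the injectivity radius of $S_1$ is bounded away from $0$ and $\infty$.
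\end{enumerate}
Then the following are equivalent:
\begin{enumerate}[\rm(i)]
\item the geodesic flow on $X$ is ergodic;
\item for every $\Gamma_2$, every ergodic $U$-joining on $Z$ is a finite cover self-joining;
\item every $\Gamma_2$ whose horocycle flow is measurably isomorphic to that of $\Gamma_1$ is conjugate to $\Gamma_1$.
\end{enumerate}
\end{thm}

Thus (ii) holds for recurrent covers of surfaces with cusps. It also holds for many surfaces with no symmetry at all, such as every $S_1$ of at most quadratic area growth (these are recurrent by \cite{CY}). The horocycle flow of a $\Z^d$-cover is ergodic for all $d$ \cite{BL}, and its geodesic flow is ergodic exactly for $d\le2$ \cite{Re}. Together with Theorem \ref{twist}, this gives the following.

\begin{cor}
Let $\Gamma_1$ be a $\Z^d$-cover with $d\geq 3$. Every ergodic $U$-joining with a regular cover is a finite cover self-joining. However, there are uncountably many groups $\Gamma_2$, no two commensurable up to conjugation, whose horocycle flows are isomorphic to that of $\Gamma_1$.
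\end{cor}

Even the non-algebraic joinings are strongly constrained. Let $d_H$ denote Hausdorff distance in $Y$.

\begin{thm}\label{structure}
Assume {\rm(a)}, {\rm(b)} or {\rm(c)}, let $\Gamma_2$ be arbitrary, and let $\mu$ be an ergodic $U$-joining. After translation by an element of $\{e\}\times U$:
\begin{enumerate}[\rm(1)]
\item $\mu$ is $\Delta(AU)$-invariant;
\item for some $k\ge1$, the fiber measure of $\mu$ over almost every $x\in X$ is uniform on a set $\Phi(x)$ of $k$ points;
\item for almost every $x$ and every $R$, all $h\in G$ with $xa_sh=xa_s$ and $\|h\|\le R$ satisfy
$d_H(\Phi(xa_s)h,\Phi(xa_s))=O(e^{-s/2})$ as $s\to\infty$.
\end{enumerate}
\end{thm}

As an application we classify factors, which was done in \cite{Pa} for $\Z$- and $\Z^2$-covers.

\begin{cor}\label{factor}
Let $\Gamma_1$ be a regular cover with ergodic horocycle flow. Let $p$ be a measure preserving $U$-equivariant map from $X$ to a $\sigma$-finite standard measure space $(W,\nu)$ with a $U$-action. Then, up to isomorphism, $p$ is the projection $X\to\Gamma'\backslash G$ for a discrete group $\Gamma'$ containing $\Gamma_1$ with finite index.
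\end{cor}

The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(i) of Theorem \ref{dichotomy} are proved without (a), (b) or (c). For (i)$\Rightarrow$(ii) we use them only to verify the mean window property of Definition \ref{W}. We have not been able to decide whether (i) implies (ii) for every surface.

\subsection*{On the proofs}
The shearing of nearby horocycles, and the plan of gaining invariance first under $A$ and then under $U^+$, go back to Ratner \cite{R1,R2}. They were adapted to infinite volume in \cite{FS,MO,Pa}. Pan's adaptation rests on a window property for return times, valid at every large scale and derived from symbolic dynamics. We require a window property at \emph{most} scales only, and this follows from a volume count (Section \ref{s:window}). The averaging over scales resembles the local entropy averages of \cite{HS}. In case (c) we move return times by short loops, in the spirit of \cite{Sa,LL}.

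The missing scales are compensated for by a quantitative form of Ratner's basic lemma \cite{R1} (Section \ref{s:gap}). It shows that non-atomic fibers would have positive dimension, whereas shearing at most scales makes their dimension arbitrarily small (Section \ref{s:fibers}).

Next we show that $\Phi$ is $U^+$-equivariant up to an exponentially small error far along almost every geodesic ray (Section \ref{s:asymp}). If the geodesic flow is recurrent, the error vanishes. For two regular covers, we use recurrence in the two \emph{base} surfaces instead (Section \ref{s:class}).

The counterexamples of Section \ref{s:twist} come from twisting along a closed geodesic, which almost every ray eventually avoids. They parallel the failure of Mostow rigidity for groups of convergence type \cite{AZ}; see also \cite{Bi}.

\subsection*{Notational convention}
We write $m$ for the Haar measure on $X$, $|\cdot|$ for Lebesgue measure on $\R$, and $\|g\|$ for the largest absolute value of an entry of $g$. A left-invariant Riemannian metric on $G$ induces the distance $d$ on $Y$. Right translation by $g$ is Lipschitz, uniformly for bounded $g$. For $z=(x,y)\in Z$ we put
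\[
zg=(xg,yg),\qquad z[g]=(x,yg),
\]
and use the same notation for images of sets and measures. Finally, $\Stab(x)=\{h\in G:xh=x\}$.

An ergodic flow whose orbits are null sets is conservative. Hopf's ratio ergodic theorem therefore applies, in both time directions, to every ergodic $U$-joining and to its marginals.

\section{Mean window property}\label{s:window}

Fix $o\in S_1$. Let $E^-\subset E\subset E^+$ be the sets of vectors in $X$ based in the closed balls about $o$ of radii $1,2,3$. Put
\[
\rho_x(T)=\int_{-T}^T\chi_E(xu_t)\,dt .
\]
Given an integer $L\ge3$, call $n$ \emph{good} for $x$ if $\rho_x(L^{n+1})\ge2\rho_x(L^n)$. Let $\bad_{L,N}(x)$ be the number of $n\in\{0,\dots,N-1\}$ that are not good.

\begin{defn}\label{W}
The group $\Gamma_1$ has the \emph{mean window property} if:
\begin{enumerate}[(W1)]
\item there is $\eta>0$ such that, for almost every $x\in E$, we have $\rho_x(T^{6/5})\ge T^\eta\rho_x(T)$ for all large $T$;
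\item $\displaystyle\lim_{L\to\infty}\limsup_{N\to\infty}\frac1N\int_E\bad_{L,N}\,dm=0$.
\end{enumerate}
\end{defn}

\begin{thm}\label{window}
If the horocycle flow on $X$ is ergodic and {\rm(a)}, {\rm(b)} or {\rm(c)} holds, then $\Gamma_1$ has the mean window property.
\end{thm}

\begin{lem}\label{returns}
In cases {\rm(a)} and {\rm(b)} of Theorem \ref{window}, $\log\rho_x(T)/\log T\to1$ for almost every $x\in E$.
\end{lem}

\begin{proof}
Fix $\epsilon>0$. We first find balls about $o$, of radii $R_n$, such that the ball of radius $R_n+1$ has area $O(e^{\epsilon n})$ and, for almost every $x\in E$, the vector $xa_n$ is based in the $n$-th ball for all large $n$. In case (b), take $R_n=n+2$.

In case (a), a bounded harmonic function on $S_1$ is the Poisson integral of a $\Gamma_1$-invariant function on the circle $G/AU$. By ergodicity of $U$ it is constant. Karlsson and Ledrappier \cite{KL} proved that, on a regular cover of a finite volume manifold of bounded curvature, this Liouville property is equivalent to the vanishing of the linear rate of escape of Brownian motion. Brownian motion in $\HH$ follows a geodesic ray, with positive linear speed and sublinear error, and the direction of the ray is uniformly distributed. Hence the distance from $o$ to $xa_s$ is $o(s)$ for almost every $x$. Balls of radius $R$ have area $O(e^R)$, so we may take $R_n=\epsilon n$.

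Let $A_n$ be the set of $x\in E$ such that $xa_n$ is based in the $n$-th ball and $\rho_x(e^n)\le e^{(1-2\epsilon)n}$. Then
\[
e^nm(A_n)=\int_X\int_0^{e^n}\chi_{A_n}(xu_t)\,dt\,dm(x).
\]
Suppose $xu_{t_0}\in A_n$ with $0\le t_0\le e^n$. Then the inner integral is at most $\rho_{xu_{t_0}}(e^n)\le e^{(1-2\epsilon)n}$. Moreover $xa_n=xu_{t_0}a_nu_{-t_0e^{-n}}$ is based within $R_n+1$ of $o$, which confines $x$ to a set of measure $O(e^{\epsilon n})$. So $m(A_n)=O(e^{-\epsilon n})$. The lemma follows from Borel--Cantelli, the monotonicity of $\rho_x$, and the bound $\rho_x(T)\le2T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{window}]
\textbf{Cases (a) and (b).} Lemma \ref{returns} gives (W1) with $\eta=1/10$. For (W2), put $q_n(x)=\rho_x(L^{n+1})/\rho_x(L^n)\geq1$. By invariance of $m$,
\[
\int_Eq_n\,dm=\int_E\int_{-L^{n+1}}^{L^{n+1}}\frac{\chi_E(xu_t)}{\rho_{xu_t}(L^n)}\,dt\,dm(x)\le2L\,m(E),
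\]
because an interval of length $L^n$ contributes at most $1$ to the inner integral. For every $q>0$,
\[
\chi_{\{q<2\}}\log(L/2)\le\log L+q/L-\log q .
\]
Apply this to $q_n$, integrate over $E$, and average over $n<N$. By Lemma \ref{returns}, the non-negative functions $\frac1N\sum_{n<N}\log q_n$ tend to $\log L$ almost everywhere. Fatou's lemma gives
\[
\limsup_{N\to\infty}\frac1N\int_E\bad_{L,N}\,dm\le\frac{2m(E)}{\log(L/2)} .
\]

\textbf{Case (c).} There is $R>1$ such that, for every $w\in X$, some $h\in\Stab(w)$ satisfies $\|h\|\le R$ and $|h_{12}|,|h_{22}|\ge1/R$. Otherwise take counterexamples $w_R$ with $R\to\infty$, and a Chabauty limit of the groups $\Stab(w_R)$. By (c) the limit is discrete, and its quotient surface has bounded injectivity radius. It is therefore non-elementary, so it contains an $h$ with $h_{12}/h_{22}\notin\{0,\infty\}$. Approximating $h$ gives a contradiction.

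Put $\epsilon=1/(5R^2)$. For $T=e^s\geq 1$, choose such an $h$ for $w=xa_s$. The M\"obius map $\tau\mapsto h\tau$ sends $[-\epsilon,\epsilon]$ into $\{\epsilon<|\tau|\le1/\epsilon\}$, with derivative at least $\epsilon$. For $|\tau|\le\epsilon$ we have $hu_\tau=u_{h\tau}p$, with $p$ lower triangular and bounded. Hence
\[
xu_{T\tau}=wu_\tau a_{-s}=whu_\tau a_{-s}=xu_{T(h\tau)}\,a_spa_{-s},
\]
and $a_spa_{-s}$ is bounded. So there is a compact set $E'$, independent of $x$ and $T$, with
\[
\int_{\epsilon T<|t|\le T/\epsilon}\chi_{E'}(xu_t)\,dt\ge\epsilon\rho_x(\epsilon T).
\]
With $\kappa=m(E')/m(E)$, the ratio ergodic theorem gives, for almost every $x$,
\[
(\kappa+o(1))\rho_x(T/\epsilon)\ge(\kappa+\epsilon+o(1))\rho_x(\epsilon T).
\]
Iterating, we find a constant $L_0$ such that, almost everywhere, $\rho_x(L_0T)\ge2\rho_x(T)$ for all large $T$. This implies (W1) and (W2).
\end{proof}

\section{Polynomial divergence and a gap lemma}\label{s:gap}

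In Sections \ref{s:gap}--\ref{s:asymp} we assume the mean window property. The group $\Gamma_2$ is arbitrary.

Use the coordinates
\[
g(b,r,c)=\begin{pmatrix}\alpha+b&r\\c&\alpha-b\end{pmatrix},\qquad\alpha=\sqrt{1+b^2+rc}>0 .
\]
Inversion changes the signs of $b,r,c$. Conjugation preserves $\alpha$, and
\begin{align}
u_{-t}\,g(b,r,c)\,u_t&=g(b-ct,\ r+2bt-ct^2,\ c),\label{shear}\\
a_{-s}\,g(b,r,c)\,a_s&=g(b,\ e^{-s}r,\ e^sc).\label{dilate}
\end{align}
Fix $\delta=1/10$. For $T\ge1$ set
\[
B_T=\{g(b,r,c):|r|\le\delta,\ |b|\le\delta/T,\ |c|\le\delta/T^2\}.
\]
These sets decrease to $B_\infty=\{u_r:|r|\le\delta\}$.

\begin{lem}\label{aperiodic}
For almost every $y\in Y$ and all large $T$, the identity is the only $\gamma\in\Stab(y)$ with $\|\gamma\|\le T^{0.41}$ and $|\gamma_{21}|\le T^{-1.9}$.
\end{lem}

\begin{proof}
Let $g$ range over a compact subset of $G$. If the assertion fails for $\Gamma_2g$ and some $T\in[2^n,2^{n+1}]$, then some $\sigma\in\Gamma_2\setminus\{e\}$ satisfies $\|\sigma\|=O(2^{0.41n})$ and $|(g^{-1}\sigma g)_{21}|\le2^{-1.9n}$. By discreteness, there are $O(2^{0.82n})$ elements of this size.

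In terms of the first column $(w_1,w_2)$ of $g$,
\[
(g^{-1}\sigma g)_{21}=\sigma_{21}w_1^2+(\sigma_{22}-\sigma_{11})w_1w_2-\sigma_{12}w_2^2 .
\]
Again by discreteness, the largest coefficient of this quadratic form is bounded away from $0$, uniformly in $\sigma\ne e$. So each $\sigma$ accounts for a set of $g$ of measure $O(2^{-0.95n})$. The total, $O(2^{-0.13n})$, is summable in $n$.
\end{proof}

Let $Z_j$ be the set of $(x,y)\in E\times Y$ for which the inequality in (W1) and the assertion of Lemma \ref{aperiodic} hold for all $T\ge j$. These sets increase, and they exhaust $E\times Y$ up to a null set for every $U$-joining.

\begin{prop}[Gap lemma]\label{gap}
There is an absolute constant $C_1$ with the following property. Let $T\ge\max(j,C_1)$, $z=(x,y)\in Z$, $y'\in Y$, and
\[
\Sigma=\{t\in\R:\ zu_t\in Z_j,\ \ y'u_t\in yu_t(B_T\setminus B_{2T})\}.
\]
If $I$ is an interval of length $T^{6/5}$ and $3I$ is its concentric triple, then
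\[
|\Sigma\cap I|\le C_1T^{-\eta}\int_{3I}\chi_E(xu_t)\,dt .
\]
\end{prop}

\begin{proof}
After a shift of time we may assume $0\in\Sigma\cap I$. Write $y'=yg_1$ with $g_1=g(b,r,c)\in B_T\setminus B_{2T}$. For $t\in\Sigma\cap I$, write $y'u_t=yu_tg_2$ with $g_2\in B_T$. Then
\[
\gamma=g_1\,u_tg_2^{-1}u_{-t}\in\Stab(y).
\]
Since $|t|\le T^{6/5}$, formula \eqref{shear} gives $\|\gamma\|=O(T^{2/5})$ and $|\gamma_{21}|=O(T^{-2})$. As $z\in Z_j$, it follows that $\gamma=e$. Thus $u_{-t}g_1u_t=g_2$, and so $|P(t/T)|\le1$, where
\[
P(\tau)=p_0+p_1\tau+p_2\tau^2=\delta^{-1}(r+2bT\tau-cT^2\tau^2).
\]

Here $|p_0|\le1$. Since $g_1\notin B_{2T}$, either $|p_1|>1$ or $|p_2|>1/4$. The set $\{|P|\le1\}$ consists of at most two intervals, and their lengths are $O(1)$. This is clear if $|p_2|\ge1/16$. Otherwise it follows from $(P')^2=p_1^2+4p_2(P-p_0)\ge1/2$ on that set.

So $\Sigma\cap I$ is covered by $O(1)$ intervals of length $T$. If one of them contains $t_0\in\Sigma\cap I$, then its intersection with $\Sigma$ has measure at most
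\[
\rho_{xu_{t_0}}(T)\le T^{-\eta}\rho_{xu_{t_0}}(T^{6/5})\le T^{-\eta}\int_{3I}\chi_E(xu_t)\,dt .\qedhere
\]
\end{proof}

\begin{cor}\label{repel}
There is $C_2$ such that, for every measure $\lambda$ on $X\times Y\times Y$ that is invariant under the diagonal action of $U$ and projects to $m$, and every $T\ge\max(j,C_1)$,
\[
\lambda\{(x,y,y'):(x,y)\in Z_j,\ y'\in y(B_T\setminus B_\infty)\}\le C_2T^{-\eta}.
\]
\end{cor}

\begin{proof}
Integrate Proposition \ref{gap} against $\lambda$ and divide by $|I|$. This gives the bound $3C_1m(E)T^{-\eta}$ with $B_T\setminus B_{2T}$ in place of $B_T\setminus B_\infty$. Now sum over the scales $2^lT$, $l\geq0$.
\end{proof}

\section{Finiteness of fibers and $\Delta(A)$-invariance}\label{s:fibers}

Let $\mu$ be an ergodic $U$-joining, scaled so that its first marginal is $m$. Its fiber measures $\mu_x$ are probability measures on $Y$, and for each $t$ we have $\mu_{xu_t}=\mu_xu_t$ almost everywhere. Call $z=(x,y)$ \emph{generic} for $\mu$ if
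\[
\frac1{\rho_x(T)}\int_{-T}^Tf(zu_t)\,dt\longrightarrow\frac{\mu(f)}{m(E)}\qquad\text{for all }f\in C_c(Z).
\]
Almost every point is generic, and a generic point determines $\mu$. If $z$ is generic for $\mu$, then $z[u_r]$ is generic for $\mu[u_r]$.

\begin{lem}\label{noU}
If $r\ne0$, then $\mu[u_r]\ne\mu$. In particular, $z$ and $z[u_r]$ cannot both be generic for $\mu$.
\end{lem}

\begin{proof}
Otherwise $\bar\mu_x=\frac1r\int_0^r\mu_xu_t\,dt$ is a $U$-invariant probability measure on $Y$, and $\bar\mu_{xu_t}=\bar\mu_x$. By ergodicity it does not depend on $x$. Since $m(X)=\infty$, the measure $\int\bar\mu_x\,dm(x)$ is then not locally finite. But this measure is the second marginal of $\mu$.
\end{proof}

\subsection{Finiteness of fiber measures}

\begin{thm}\label{finite}
There is $k\geq1$ such that almost every $\mu_x$ is uniform on a set $\Phi(x)$ of $k$ points.
\end{thm}

\begin{proof}
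The function $(x,y)\mapsto\mu_x(\{y\})$ is invariant, hence constant almost everywhere. It suffices to show that the constant is positive. Suppose, to the contrary, that almost every $\mu_x$ is non-atomic.

\textbf{Step 1: choices.} Take a compact set $K\subset E\times Y$ of generic points with $\mu(K)>0.9\,m(E)$. By the ratio ergodic theorem, there are $j$, $T_0$ and a compact set $K_0\subset K\cap Z_j$ of positive measure such that
\begin{equation}\label{ninety}
\int_{-T}^T\chi_K(zu_t)\,dt\ge0.9\,\rho_x(T)>0\qquad(z=(x,y)\in K_0,\ T\ge T_0).
\end{equation}
By (W2) and Markov's inequality, we can fix $L\geq10$, as large as we wish, such that for all large $N$ the set
\[
E_N=\{x\in E:\bad_{L,N}(x)\le\eta N/16\}
\]
satisfies $m(E\setminus E_N)\le\mu(K_0)/2$. Put $\kappa=\delta L^{-8}/8$. By Lemma \ref{noU} and the compactness of $K$, there is $T_1$ such that
\begin{equation}\label{smallr}
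z,\ z[g]\in K\ \text{ and }\ g=g(b,r,c)\in B_{T_1}\quad\Longrightarrow\quad|r|\le\kappa .
\end{equation}

\textbf{Step 2: no separation at good scales.} We claim that the following holds for all $n\ge n_1$, where $n_1$ depends only on the choices above. If $n-2$ and $n-4$ are good for $x$, if $z=(x,y)$ and $z[g]$ lie in $K_0$, and if $g\in B_{L^n}$, then $g\in B_{L^{n+1}}$.

Write $g=g(b,r,c)$, so that $|r|\le\kappa$. Let $l\in\{n-2,n-4\}$. The range $L^l<|t|\le L^{l+1}$ contributes at least half of $\rho_x(L^{l+1})$. By \eqref{ninety}, it therefore contains a time $t$ at which both $zu_t$ and $z[g]u_t$ lie in $K$. By \eqref{shear}, $u_{-t}gu_t\in B_{L^n/2}$. Then \eqref{smallr} gives $|r+2bt-ct^2|\le\kappa$.

Calling these two times $t_1$ and $t_2$, we obtain
\[
|2b-ct_1|\le2\kappa L^{2-n},\qquad|2b-ct_2|\le2\kappa L^{4-n},
\]
with $|t_1-t_2|\ge L^{n-2}/2$ and $|t_1|\le L^{n-1}$. Hence $|c|\le8\kappa L^{6-2n}$ and $|b|\le5\kappa L^{5-n}$. By the choice of $\kappa$, this proves the claim.

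\textbf{Step 3: covering the fibers.} Call a Borel set $D\subset Y$ a \emph{$T$-cell} if $y'\in yB_T$ for all $y,y'\in D$. For $T\ge L$, every $T$-cell is a union of $O(L^3)$ $LT$-cells, with an absolute implied constant. To see this, conjugate by $a_s$ with $e^s=LT$. By \eqref{dilate}, $B_{LT}$ becomes the coordinate cube of radius $\delta/(LT)$. The set $B_T$ becomes a box inside $B_1$ whose sides are $1$, $L$ and $L^2$ times as long. The coordinates of $g^{-1}g'$ are smooth on $B_1\times B_1$ and vanish on the diagonal. So it suffices to cut the box into cubes whose side is a small constant times $1/(LT)$. We may assume $L$ was chosen so large that the number of pieces is at most $L^4$.

Let $Y_x=\{y:(x,y)\in K_0\}$. It is a union of boundedly many $L^{n_1}$-cells, uniformly in $x$. Now pass from the scale $L^n$ to $L^{n+1}$, for $n_1\le n<N$. By Step 2, the cells need to be subdivided at no more than $2\bad_{L,N}(x)$ of these steps. So, for $x\in E_N$ and $T=L^N$, the set $Y_x$ is a disjoint union of $O(T^{\eta/2})$ $T$-cells.

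\textbf{Step 4: contradiction.} Let $\lambda=\int\delta_x\otimes\mu_x\otimes\mu_x\,dm(x)$. We have $\int_{E_N}\mu_x(Y_x)\,dm\ge\mu(K_0)/2$. Two applications of Cauchy--Schwarz give
\[
\lambda\{y,y'\in Y_x,\ y'\in yB_T\}\ge c_0T^{-\eta/2},
\]
with $c_0>0$ independent of $N$. If $y,y'\in Y_x$ and $y'\in yB_\infty$, then $y'=y$ by Lemma \ref{noU}. Such triples form a $\lambda$-null set, because the fibers are non-atomic. Corollary \ref{repel} therefore bounds the left side by $C_2T^{-\eta}$. This is impossible for large $N$.
\end{proof}

\subsection{$\Delta(A)$-invariance}

\begin{thm}\label{Ainv}
For some $\sigma\in\R$, the joining $\mu[u_\sigma]$ is $\Delta(A)$-invariant.
\end{thm}

\begin{proof}
The measure $\mu a_s$ is an ergodic joining with first marginal $m$. Its fiber over $x$ is uniform on $\Phi(xa_{-s})a_s$. Let $\lambda_s$ be the fiberwise product of $\mu$ and $\mu a_s$ over $X$. Choose $j$ with $\mu(Z_j)>0$, and then a large $T$ with $C_2T^{-\eta}<\mu(Z_j)/k$.

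By Lusin's theorem, $\Phi(xa_{-s})a_s\to\Phi(x)$ in measure on $E$ as $s\to0$. Thus
\[
\liminf_{s\to0}\lambda_s\{(x,y)\in Z_j,\ y'\in yB_T\}\ge\mu(Z_j)/k .
\]
By Corollary \ref{repel}, $\lambda_s\{y'\in yB_\infty\}>0$ for all small $s$. So there are a point $z$ generic for $\mu$ and an $r$ such that $z[u_r]$ is generic for $\mu a_s$. Hence $\mu a_s=\mu[u_r]$.

Let $H$ be the stabilizer of $\mu$ in $\Delta(A)(\{e\}\times U)$. We have shown that the first projection $H\to A$ is onto, and by Lemma \ref{noU} it is injective. The second components of $H$ therefore form an abelian subgroup of $AU$. This subgroup contains $u_\sigma a_1u_{-\sigma}$ for some $\sigma$, so it lies in the centralizer $u_\sigma Au_{-\sigma}$. Thus $H=\{(a_s,u_\sigma a_su_{-\sigma}):s\in\R\}$, which proves the theorem.
\end{proof}

From now on we replace $\mu$ by $\mu[u_\sigma]$. A Borel map that is equivariant almost everywhere, for each group element, agrees almost everywhere with one that is strictly equivariant on an invariant conull set \cite[Proposition B.5]{Zi}. So we may assume that there is an $AU$-invariant conull set $X'\subset X$ with
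\begin{equation}\label{equiv}
\Phi(xp)=\Phi(x)p\qquad(x\in X',\ p\in AU).
\end{equation}

\section{Asymptotic rigidity of $AU$-equivariant maps}\label{s:asymp}

\begin{prop}\label{asymp}
For each $R\ge1$ there is $C_R$ such that, for almost every $x$, the measure of the set of $w\in[-R,R]$ satisfying $xa_sv_w\in X'$ and
\begin{equation}\label{close}
d_H\big(\Phi(xa_sv_w),\Phi(xa_s)v_w\big)\le C_Re^{-s/2}
\end{equation}
tends to $2R$ as $s\to\infty$.
\end{prop}

\begin{proof}
Choose $j$ and a compact set $K\subset E^+\cap X'$ such that:
\begin{itemize}
\item $\Phi$ is continuous on $K$;
\item $\{x\}\times\Phi(x)\subset Z_j$ for $x\in K\cap E$;
\item $m(E^+\setminus K)<m(E^-)/100$.
\end{itemize}
Let $D_i$ be the set of $x\in X'$ such that $\rho_x(i)\ge1$ and, for every bounded interval $J\supset[-i,i]$,
\begin{equation}\label{fifty}
\int_J\chi_{E^+\setminus K}(xu_t)\,dt\le\frac1{50}\int_J\chi_{E^-}(xu_t)\,dt .
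\end{equation}
By the ratio ergodic theorem, $\bigcup_iD_i$ is conull.

We will prove \eqref{close} whenever $|w|\le R$, both $x$ and $x'=xv_c$ lie in $D_i$, where $c=we^{-s}$, and $s$ is large in terms of $i$ and $R$. This suffices: by Lebesgue's density theorem, for almost every $x\in D_i$ the point $0$ is a density point of $\{c:xv_c\in D_i\}$.

\textbf{Step 1: a doubling scale.} There is $T\in[e^{0.9s},e^{0.95s}]$ with
\begin{equation}\label{doubling}
\rho_x(3T)\le3^{20}\rho_x(T).
\end{equation}
Otherwise, iterating the opposite inequality from $T=e^{0.9s}$ would give $\rho_x(3e^{0.95s})\ge e^s$. This contradicts the bound $\rho_x(T)\le2T$. Put $J=[-T,T]$.

\textbf{Step 2: simultaneous returns.} For $t\in J$ we have $v_cu_{\beta(t)}=u_tp(t)$, where
\[
\beta(t)=\frac t{1-ct},\qquad p(t)=\begin{pmatrix}1-ct&0\\c&(1-ct)^{-1}\end{pmatrix}.
\]
Since $|c|T\le Re^{-0.05s}$, we have $p(t)\to e$ and $\beta'(t)\to1$ uniformly on $J$ as $s\to\infty$. Let
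\[
\mathcal G=\{t\in J:\ xu_t\in K\cap E,\ \ xu_tp(t)\in K\}.
\]
By \eqref{fifty}, the times $t\in J$ with $xu_t\in E\setminus K$ have measure at most $\rho_x(T)/50$. If $xu_t\in E$, then $x'u_{\beta(t)}=xu_tp(t)\in E^+$. If $x'u_{\beta(t)}\in E^-$, then $xu_t\in E$. So \eqref{fifty} for $x'$ and the interval $\beta(J)$, together with $1/2\le\beta'\le2$, shows that the times $t\in J$ with $xu_t\in E$ and $xu_tp(t)\notin K$ have measure at most $4\rho_x(T)/50$. Hence
\[
|\mathcal G|\ge0.9\,\rho_x(T).
\]

\textbf{Step 3: a long period of closeness.} Fix a large constant $T_1$, depending only on $j,k,\eta$. Put $\Psi=\Phi(x')v_{-c}$. By \eqref{equiv},
\[
\Psi u_t=\Phi\big(xu_tp(t)\big)p(t)^{-1}.
\]
Let $y\in\Phi(x)$. For large $s$, uniform continuity of $\Phi$ on $K$ shows that $\Psi u_t$ meets $yu_tB_{T_1}$ for every $t\in\mathcal G$. So there are $y'\in\Psi$ and $\mathcal G'\subset\mathcal G$, with $|\mathcal G'|\ge0.9\rho_x(T)/k$, such that $y'u_t\in yu_tB_{T_1}$ for all $t\in\mathcal G'$. Note that $(x,y)u_t\in Z_j$ for these $t$.

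For each $T'=2^lT_1\le T^{5/6}$, cover $J$ by consecutive intervals of length $(T')^{6/5}$, and apply Proposition \ref{gap} at scale $T'$. The tripled intervals lie in $[-3T,3T]$ and overlap at most three times. By \eqref{doubling},
\[
|\{t\in\mathcal G':y'u_t\in yu_t(B_{T'}\setminus B_{2T'})\}|\le3^{21}C_1(T')^{-\eta}\rho_x(T).
\]
If $T_1$ is large enough, the sum of these bounds over $l$ is less than $\rho_x(T)/(2k)$. Hence there is $t\in\mathcal G'$ such that
\[
y'u_t=yu_tg,\qquad g\in B_{T^{5/6}}\subset B_{e^{3s/4}} .
\]

\textbf{Step 4: conclusion.} With $\tau=te^{-s}\in[-1,1]$, we have
\[
y'a_s=ya_s\,u_\tau(a_{-s}ga_s)u_{-\tau}.
\]
By \eqref{dilate}, all three coordinates of $a_{-s}ga_s$ are at most $e^{-s/2}$ in absolute value. Also $y'a_s\in\Phi(xa_sv_w)v_{-w}$. So every point of $\Phi(xa_s)v_w$ lies within $O_R(e^{-s/2})$ of $\Phi(xa_sv_w)$. Exchanging the roles of $x$ and $x'$ completes the proof of \eqref{close}.
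\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Since $\mu$ is ergodic, so is the horocycle flow on $X$, and Theorem \ref{window} applies. Parts (1) and (2) are Theorems \ref{Ainv} and \ref{finite}.

For (3), write $x_s=xa_s$ and let $h\in\Stab(x_s)$ with $\|h\|\le R$. As $\det h=1$, we have $|h_{11}+h_{12}w|\ge1/(4R)$ on one of the intervals $[1/2,1]$ and $[-1,-1/2]$. On that interval,
\[
hv_w=v_{w'}p,\qquad w'=\frac{h_{21}+h_{22}w}{h_{11}+h_{12}w},\qquad p\in AU .
\]
Here $w'$ and $p$ are bounded and $w\mapsto w'$ is bi-Lipschitz, with constants depending only on $R$. So, for large $s$, we can choose $w$ such that both $w$ and $w'$ satisfy the conclusion of Proposition \ref{asymp}, applied with a larger value of $R$. Writing $\approx$ for equality up to Hausdorff distance $O_R(e^{-s/2})$, we get
\[
\Phi(x_s)hv_w=\Phi(x_s)v_{w'}p\approx\Phi(x_sv_{w'})p=\Phi(x_shv_w)=\Phi(x_sv_w)\approx\Phi(x_s)v_w .
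\]
Now multiply on the right by $v_{-w}$.
\end{proof}

\section{Joining classification}\label{s:class}

We keep $\mu$, $\Phi$ and $k$ as above. Let
\[
\mathcal C=\{q\in G:\ \text{the $\Gamma_1$-orbit of $\Gamma_2q$ in $Y$ has at most $k$ points}\}.
\]

\begin{lem}\label{finish}
If some generic point has the form $(\Gamma_1g,\Gamma_2qgu_r)$ with $q\in\mathcal C$, then $\mu$ is a finite cover self-joining.
\end{lem}

\begin{proof}
The group $\Gamma_0=\Gamma_1\cap q^{-1}\Gamma_2q$ has index at most $k$ in $\Gamma_1$. The map $\Gamma_0g\mapsto(\Gamma_1g,\Gamma_2qgu_r)$ is therefore proper. Its image is closed, is $\Delta(U)$-invariant and contains a generic point, so it carries $\mu$.

The fibers of this image over $X$ have at most $k$ points, while $\mu_x$ is uniform on $k$ points. So $\mu_x$ is uniform on the whole fiber, and $\mu$ is the image of a Haar measure on $\Gamma_0\backslash G$. The second marginal of $\mu$ is then $[q^{-1}\Gamma_2q:\Gamma_0]$ times a Haar measure on $Y$. Hence this index is finite as well.
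\end{proof}

\subsection{Recurrent geodesic flow}

\begin{thm}\label{recurrent}
If $\Gamma_1$ has the mean window property and its geodesic flow is ergodic, then for any $\Gamma_2$ every ergodic $U$-joining is a finite cover self-joining.
\end{thm}

\begin{proof}
Put
\[
D(x)=\int_{-1}^1\min\{1,d_H(\Phi(xv_w),\Phi(x)v_w)\}\,dw .
\]
By Proposition \ref{asymp}, $D(xa_s)\to0$ for almost every $x$. The geodesic flow is conservative, so almost every point of $\{D>\epsilon\}$ returns to this set at arbitrarily large times. Hence $D=0$ almost everywhere.

The elements $g$ such that $\Phi(xg)=\Phi(x)g$ almost everywhere form a subgroup of $G$. It contains $AU$ and some $v_w\neq e$, so it is all of $G$. Consequently $\Phi(\Gamma_1g)=Fg$ for almost every $g$, where $F\subset Y$ is a fixed set of $k$ points. This set is $\Gamma_1$-invariant, so Lemma \ref{finish} applies.
\end{proof}

\subsection{Two regular covers}

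\begin{proof}[Proof of Theorem \ref{covers}]
By Theorem \ref{structure}, we may assume that $\mu$ is as above.

\textbf{Step 1: the set $\mathcal C$.} Since $\Lambda_i$ normalizes $\Gamma_i$, we have $\Lambda_2\,\mathcal C\Lambda_1=\mathcal C$. Fix hyperbolic elements $\gamma',\gamma''\in\Gamma_1$ with distinct axes, and set
\[
\Theta(q)=\big(q(\gamma')^{k!}q^{-1},\ q(\gamma'')^{k!}q^{-1}\big).
\]
The centralizers of $(\gamma')^{k!}$ and $(\gamma'')^{k!}$ meet trivially. So $\Theta:G\to G\times G$ is an injective immersion, and it is bi-Lipschitz on compact sets. Since $\Theta(\mathcal C)\subset\Gamma_2\times\Gamma_2$, every compact set contains only finitely many points of $\mathcal C$.

\textbf{Step 2: recurrence in the bases.} Choose a compact set $\Omega\subset G$ whose images in $\Lambda_1\backslash G$ and $\Lambda_2\backslash G$ each have more than $0.99$ of the total volume. Fix a generic point $z=(x,y)=(\Gamma_1g_1,\Gamma_2g_2)$ such that $x\in X'$, $y\in\Phi(x)$, Theorem \ref{structure}(3) holds at $x$, and
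\[
\mathcal T=\{s\ge0:\ g_ia_s\in\Lambda_i\Omega\text{ for }i=1,2\}
\]
has lower density at least $0.98$. Almost every $z$ qualifies, by Birkhoff's theorem on each $\Lambda_i\backslash G$. The density bound implies that $\mathcal T$ meets $[s+1,1.1s]$ for all large $s$.

For $s\in\mathcal T$, write $g_ia_s=\lambda_{i,s}\omega_{i,s}$ with $\lambda_{i,s}\in\Lambda_i$ and $\omega_{i,s}\in\Omega$. Put $q_s=\omega_{2,s}\omega_{1,s}^{-1}$. These elements stay in a compact set.

\textbf{Step 3: $q_s$ is exponentially close to $\mathcal C$.} By normality, $\Stab(xa_s)=\omega_{1,s}^{-1}\Gamma_1\omega_{1,s}$, and $\Lambda_2$ acts on $Y$ on the left by isometries. The set
\[
F_s=\lambda_{2,s}^{-1}\Phi(xa_s)\,\omega_{1,s}^{-1}\subset Y
\]
has $k$ points and contains $\Gamma_2q_s$. By Theorem \ref{structure}(3), $d_H(F_s\gamma,F_s)=O(e^{-s/2})$ for each fixed $\gamma\in\Gamma_1$. So, for fixed $\gamma_0,\dots,\gamma_k\in\Gamma_1$, two of the points $\Gamma_2q_s\gamma_i$ are within $O(e^{-s/2})$ of each other.

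This has two consequences. First, every limit point of $q_s$ as $s\to\infty$ lies in $\mathcal C$. So there are $q_s'\in\mathcal C$ with $d(q_s,q_s')\to0$. Second, taking $\gamma_i=\gamma^i$ gives $d(\Gamma_2q_s\gamma^{k!},\Gamma_2q_s)=O(e^{-s/2})$. So $\Theta(q_s)$ lies within $O(e^{-s/2})$ of a point of $\Gamma_2\times\Gamma_2$. By discreteness, that point is $\Theta(q_s')$ for large $s$. Step 1 now gives
\[
d(q_s,q_s')=O(e^{-s/2}).
\]
Setting $Q_s=\lambda_{2,s}q_s'\lambda_{1,s}^{-1}\in\mathcal C$, we can rewrite this as
\begin{equation}\label{shadow}
g_2a_s=Q_sg_1a_s\epsilon_s,\qquad d(\epsilon_s,e)=O(e^{-s/2}).
\end{equation}

\textbf{Step 4: $Q_s$ stabilizes.} Let $s<s'\le1.1s$ be large elements of $\mathcal T$. Multiplying \eqref{shadow} on the right by $a_{s'-s}$ gives $g_2a_{s'}=Q_sg_1a_{s'}\epsilon'$, with $d(\epsilon',e)=O(e^{-0.4s})$. Hence
\[
\lambda_{2,s'}^{-1}Q_s\lambda_{1,s'}=\omega_{2,s'}(\epsilon')^{-1}\omega_{1,s'}^{-1}
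\]
is a point of $\mathcal C$ at distance $o(1)$ from $q_{s'}$. By Step 1 it equals $q_{s'}'$. In other words, $Q_s=Q_{s'}$.

By Step 2, $Q_s$ therefore takes a single value $Q\in\mathcal C$ along a sequence $s\to\infty$. By \eqref{shadow}, the element $g=(Qg_1)^{-1}g_2$ satisfies $a_{-s}ga_s\to e$ along this sequence, which forces $g\in U$. So $z=(\Gamma_1g_1,\Gamma_2Qg_1u_r)$ for some $r$, and Lemma \ref{finish} completes the proof.
\end{proof}

\section{Non-algebraic joinings}\label{s:twist}

We use Hopf's dichotomy \cite[Th\'eor\`eme 1.7]{Ro}: on any hyperbolic surface, either the geodesic flow is conservative and ergodic, or almost every geodesic ray leaves every compact set.

\begin{thm}\label{twist}
Suppose that the horocycle flow on $X$ is ergodic and the geodesic flow is not. Then there are groups $\Gamma^\tau$, $\tau\in\R$, and measure preserving $AU$-equivariant isomorphisms $X\to\Gamma^\tau\backslash G$. Each class under commensurability up to conjugation contains $\Gamma^\tau$ for at most countably many $\tau$.
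\end{thm}

\begin{proof}
The group $\Gamma_1$ acts ergodically on the circle, so its limit set is the whole circle. Since $S_1$ has infinite area, it is then of infinite type, and it contains a simple closed geodesic $\ell$. Cut $S_1$ along $\ell$ and reglue after a left twist of length $\tau$. This gives a complete hyperbolic surface $\Gamma^\tau\backslash\HH$, and an isometry $\iota$ between the complements of $\ell$ in the two surfaces. It preserves the distance to $\ell$. On vectors based at distance at least $1$ from $\ell$, we have $\iota(xg)=\iota(x)g$ for all $g$ in a fixed neighborhood of $e$.

Let $D\subset X$ and $D^\tau\subset\Gamma^\tau\backslash G$ be the $AU$-invariant sets of vectors whose forward rays leave every compact set. For $x\in D$, the point
\[
\phi(x)=\iota(xa_s)a_{-s}
\]
does not depend on $s$ once $s$ is large. The map $\phi:D\to D^\tau$ is a bijection, whose inverse is defined in the same way from $\iota^{-1}$. It clearly commutes with $A$. It also commutes with $U$, because for large $s$
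\[
\phi(xu_t)=\iota(xa_su_{te^{-s}})a_{-s}=\iota(xa_s)u_{te^{-s}}a_{-s}=\phi(x)u_t .
\]
The set $D$ is an increasing union of sets on each of which a single value of $s$ works, so $\phi$ preserves Haar measure. By Hopf's dichotomy, $D$ is conull. Then $D^\tau$ has positive measure, and by the dichotomy again it is conull. This proves the first assertion.

Since the limit set is the whole circle, the axis of some hyperbolic $\gamma\in\Gamma_1$ crosses a lift of $\ell$. Suppose there are $n\geq1$ crossings per period. At each crossing take the unit vector tangent to the lift and pointing to the left of the axis. Let $h_i\in G$ carry the $i$-th of these vectors to the next by right translation. The element of $\Gamma^\tau$ corresponding to $\gamma$ is conjugate to
\[
a_\tau h_1a_\tau h_2\cdots a_\tau h_n .
\]
Distinct lifts of $\ell$ have no common endpoint, so $(h_i)_{11}\ne0$. The trace of this product is thus an exponential polynomial in $\tau$ with non-zero leading term $e^{n\tau/2}\prod_i(h_i)_{11}$. It takes each value at most countably often. On the other hand, the groups in one commensurability class have only countably many traces in total, since each of their elements has a non-zero power conjugate into one fixed countable group. This proves the second assertion.
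\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
Theorems \ref{window} and \ref{recurrent} give (i)$\Rightarrow$(ii). The graph of an isomorphism carries an ergodic joining for which both projections are almost everywhere injective. If it is a finite cover self-joining, both indices equal $1$, so $\Gamma_1=q^{-1}\Gamma_2q$. This gives (ii)$\Rightarrow$(iii). Finally, Theorem \ref{twist} gives (iii)$\Rightarrow$(i).
\end{proof}

\section{$U$-factor classification}

\begin{proof}[Proof of Corollary \ref{factor}]
Regard $p$ as a map on $G$, and let
\[
\Gamma'=\{q\in G:p(qg)=p(g)\text{ for almost every }g\}.
\]
This is a closed subgroup containing the Zariski dense group $\Gamma_1$, so it is either discrete or equal to $G$. Fix $W_0\subset W$ with $0<\nu(W_0)<\infty$, and put $f=\chi_{W_0}\circ p$. This function is $\Gamma'$-invariant, non-zero, and integrable on $X$. Hence $\Gamma'$ is discrete and $[\Gamma':\Gamma_1]<\infty$.

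Disintegrate $m=\int m_w\,d\nu(w)$ over $p$. As in \cite{Pa}, consider the self-joining $\bar\mu=\int m_w\otimes m_w\,d\nu(w)$. The marginals of its restriction to an invariant set are $U$-invariant and at most $m$, so they are multiples of $m$. Thus almost every ergodic component of $\bar\mu$ is a joining carried by $\{(x,x'):p(x)=p(x')\}$. By Theorem \ref{covers}, such a component is a finite cover self-joining, whose parameters $q,r$ satisfy
\[
p(qgu_r)=p(g)\qquad\text{for almost every }g .
\]

We claim that $r=0$. The identity above shows that $q$ normalizes $\Gamma'$. So left translation by $q$ is a unitary operator on $L^2(\Gamma'\backslash G)$ commuting with $G$. Decompose this representation as a direct integral over the spectrum of that operator. Almost every non-zero component of $f$ is then an eigenvector of $u_r$. If $r\ne0$, the Howe--Moore theorem on decay of matrix coefficients \cite[Theorem 2.2.20]{Zi} makes these components $G$-invariant. Then $f$ is constant, which is impossible in infinite volume.

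Hence $r=0$ and $q\in\Gamma'$. So $\bar\mu$-almost every pair has a single image in $\Gamma'\backslash G$. This means that the map $\Gamma'\backslash G\to W$ induced by $p$ is injective on a conull set.
\end{proof}

\end{document}
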